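\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Sp}{\mathrm{Sp}}

\begin{document}
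\title[Albanese kernels and Heegner points]{On the Albanese kernel of Fermat hypersurfaces and CM abelian varieties via Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the group of zero-cycle classes of degree zero on a diagonal hypersurface of \emph{any} degree $d\geq 3$ and \emph{any} dimension $\geq 2$ over a totally real field is $p$-divisible modulo torsion, for all but finitely many primes $p\equiv 1 \pmod d$. We prove the analogous statement for the Albanese kernel of every abelian variety with conjugate self-dual complex multiplication over a CM field. For all these varieties, the Bloch--Beilinson conjecture on zero-cycles therefore follows from the finite generation of the Chow group. The key step writes a point of a Mordell--Weil group of arbitrary rank, up to a bounded multiple, as a norm from a ring class field of large degree. No finiteness of Tate--Shafarevich groups is assumed.
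\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth projective geometrically connected variety over a number field. Its Albanese kernel $T(X)\subseteq \CH_0(X)$ is the group of classes of degree zero with trivial image in the Albanese variety. For a prime $p$, we say that \emph{$X$ has property $(\mathrm D_p)$} if
$$T(X)\otimes \Q_p/\Z_p=0,$$
that is, if $T(X)$ is $p$-divisible modulo torsion.

We prove the following three statements.
\begin{enumerate}
\item[Thm.~\ref{thm:fermat}.] Diagonal hypersurfaces of degree $d$ over totally real fields have $(\mathrm D_p)$ for almost all $p\equiv 1\pmod d$.
\item[Thm.~\ref{thm:cm}.] Abelian varieties with conjugate self-dual complex multiplication have $(\mathrm D_p)$ for almost all $p$ that split completely in the CM algebra.
\item[Cor.~\ref{cor:bass}.] For these varieties, the finite generation of $\CH_0$ implies the Bloch--Beilinson conjecture on zero-cycles.
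\end{enumerate}

\subsection{Zero-cycles on diagonal hypersurfaces}
\subsubsection{}
There are two basic conjectures on $\CH_0(X)$ (see \cite{beilinson,bloch}).
\begin{itemize}
\item[(FG)] (Swinnerton-Dyer, Bass) The group $\CH_0(X)$ is finitely generated.
\item[(BB)] (Bloch, Beilinson) The group $T(X)$ is torsion.
\end{itemize}
If $X$ carries a non-zero holomorphic form of degree $\geq 2$, then $T(X_\C)$ is infinite dimensional by the theorems of Mumford and Roitman \cite{mumford}, so both conjectures depend on the arithmetic of the ground field. Conjecture (FG) says nothing in itself about the rank of $T(X)$. Property $(\mathrm D_p)$ is the link between the two: it follows from (BB) for every $p$, and if it holds for a single $p$, then (FG) implies (BB).

\subsubsection{}
Our first result establishes this property for hypersurfaces of every degree and dimension, in particular for the Fermat surfaces of general type and the Fermat quintic threefold.

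\begin{thm}\label{thm:fermat}
Let $k$ be a totally real field, let $d\geq 3$ and $n\geq 2$, and let $X\subseteq \mathbb P^{n+1}_k$ be the hypersurface
$$a_0x_0^d+\cdots+a_{n+1}x_{n+1}^d=0,\qquad a_i\in k^\times .$$
Let $p\geq 7$ be a prime with $p\equiv 1\pmod d$ which is unramified in $k$ and prime to all the $a_i$. Then $X$ has $(\mathrm D_p)$. Equivalently, every homomorphism $\CH_0(X)\to\Z_p$ is a $\Q_p$-multiple of the degree.
\end{thm}
\begin{proof}
See \S\ref{subsec:proof-fermat}.
\end{proof}

\subsection{Abelian varieties with complex multiplication}
Let $M$ be a CM field and let $c$ be a complex conjugation. Write $\varepsilon$ for the cyclotomic character. An abelian variety $A/M$ has \emph{conjugate self-dual CM by $\mathsf E$} if
\begin{itemize}
\item $\mathsf E\subseteq \mathrm{End}_M(A)\otimes\Q$ is a product of CM fields of total degree $2\dim A$, and
\item every character $\psi$ of $G_M$ occurring in a Tate module of $A$ satisfies $\psi\psi^c=\varepsilon$.
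\end{itemize}
This class is stable under products and under extension of $M$ to a larger CM field. It contains the base change to a suitable $M$ of any product of CM elliptic curves over a totally real field, with repeated factors allowed.

\begin{thm}\label{thm:cm}
Let $A/M$ have conjugate self-dual CM by $\mathsf E$. Let $p\geq7$ be a prime which is unramified in $M$ and splits completely in $\mathsf E$, and assume that $A$ has good reduction above $p$. Then $A$ has $(\mathrm D_p)$.
\end{thm}
\begin{proof}
See \S\ref{subsec:proof-cm}.
\end{proof}

\subsection{Finite generation and the Bloch--Beilinson conjecture}
\begin{cor}\label{cor:bass}
Let $X$ be a variety as in Theorem \ref{thm:fermat} or Theorem \ref{thm:cm}. Every finitely generated quotient of $T(X)$ is finite. Hence $\CH_0(X)$ is finitely generated modulo torsion if and only if $T(X)$ is torsion. In particular, {\rm (FG)} implies {\rm (BB)} for $X$.
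\end{cor}
\begin{proof}
There are infinitely many primes $p$ as in the theorems, and a group which is $p$-divisible modulo torsion does not surject onto $\Z$. The group $\CH_0(X)/T(X)$ is finitely generated by the Mordell--Weil theorem.
\end{proof}

\begin{rem}
We do not prove (BB) itself: our argument leaves open that $T(X)$ modulo torsion is a non-zero $p$-divisible group. It also gives no information at the primes excluded in the theorems.
\end{rem}

\subsection{The method and its relation to earlier work}
A homomorphism from the Chow group of a product $B_1\times B_2$ of abelian varieties over $F$ to $\Z_p$ gives a Galois invariant pairing $\langle P,Q\rangle$ between algebraic points. On points defined over $L$, its denominator is at most $[L:F]$. We show that such a pairing vanishes in three steps.
\begin{enumerate}
\item It vanishes on CM points of Shimura curves. Otherwise its values would be the Fourier coefficients of a Hilbert--Siegel cusp form which the theta correspondence forbids.
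\item For arbitrary rational points $P$ and $Q$, there are cyclic ring class extensions of large degree $p^n$ in which bounded multiples of $P$ and $Q$ are congruent modulo $p^n$ to combinations of CM points. The bound on denominators then forces $\langle P,Q\rangle=0$.
\item A multiple of any zero-cycle can be moved to points defined over CM fields. A tensor product $N_1\otimes N_2$ of rank one motives can also be rewritten as $N_1\chi\otimes N_2\chi^{-1}$. We choose $\chi$ so that the two factors appear on a common Shimura curve and have different residual representations. This is what allows self-products and base fields of even degree.
\end{enumerate}

Property $(\mathrm D_p)$ is the analogue for zero-cycles of Raskind's theorem on $K_1$ of curves \cite{raskind}; see \cite{hs} for recent divisibility results for higher Chow groups. For surfaces with $p_g>0$ over number fields, the closest published work that we know concerns either the torsion subgroup of $T(X)$ (Langer--Saito \cite{ls}, and Otsubo \cite{otsubo} for the Fermat quartic) or the construction of explicit rational equivalences (Gazaki--Love \cite{gl}).

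Step (1) uses Kudla's special cycles \cite{kudla} and the modularity theorem of Yuan--Zhang--Zhang \cite{yzz1}, which is conditional on convergence. Convergence was proved over $\Q$ by Bruinier--Raum \cite{br}. We obtain the case we need by adapting an argument of Pollack \cite{pollack}. Qiu--Zhang \cite{qz} have also deduced vanishing in Chow groups from representation theory.

Step (2) develops Kolyvagin's discovery that derived Heegner points can generate Selmer groups of any rank \cite{kolyvagin}. Like \c Ciperiani--Wiles \cite{cw}, we combine auxiliary ramified primes with an anticyclotomic tower, so that non-vanishing of the kind proved by Cornut and Vatsal \cite{cornut,cv} can replace Kolyvagin's conjecture. The Selmer group calculus is that of Howard \cite{howard}. The moving lemma in step (3) is a variant of a theorem of Scheiderer \cite{scheiderer}.

\subsection{Working hypotheses}\label{subsec:hyp}
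The following data are fixed in \S\S\ref{sec:review}--\ref{sec:norms}.

\subsubsection{}
Let $F\neq\Q$ be totally real, let $M/F$ be a CM quadratic extension, and let $p\geq7$. Let $E$ be a CM field in which $p$ splits completely, with a fixed embedding $E\subseteq\Q_p$. For $i=1,2$, let $A_i/M$ be an abelian variety of dimension $\frac12[E:\Q]$ with an action of $\cO_E$ and with good reduction above $p$. Let $\psi_i:G_M\to\Z_p^\times$ be the character on $T_pA_i\otimes_{\cO_E}\Z_p$. We assume:
\begin{itemize}
\item[(H1)] $\psi_i\psi_i^c=\varepsilon$ for $i=1,2$.
\item[(H2)] There is a place $v_0\nmid 2p$ of $F$, inert in $M$, at which both $\psi_i$ are tamely ramified, of order $\geq 3$ on inertia.
\item[(H3)] Whenever $\{i,j\}=\{1,2\}$, there is $\sigma_i\in G_M$ with $\varepsilon(\sigma_i)=-1$, $\psi_i(\sigma_i)=1$ and $\psi_j(\sigma_i)\not\equiv\pm1\pmod p$.
\end{itemize}

\subsubsection{}
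Put $B_i=\mathrm{Res}_{M/F}A_i$ and
$$\sB_i(L)=B_i(L)\otimes_{\cO_E}\Z_p,\qquad \bT_i=T_pB_i\otimes_{\cO_E}\Z_p=\mathrm{Ind}_M^F\psi_i .$$
The group $\sB_i(L)$ is a direct summand of $B_i(L)\otimes_\Z\Z_p$. By (H1) and the oddness of $\bT_i$, we have $\det \bT_i=\varepsilon$. By (H3), $\bT_i/p$ is absolutely irreducible, and its image has order prime to $p$.

Thus $\bT_i$ belongs to a cuspidal Hilbert modular representation $\pi_i$ of parallel weight two and trivial central character. It is supercuspidal of depth zero at $v_0$, and $\pi_1\not\simeq\pi_2$ by (H3).

At a place above $p$, the character $\psi_i$ comes from a $p$-divisible group of height one, so it equals $1$ or $\varepsilon$ on inertia. By (H1), every place of $F$ above $p$ therefore splits in $M$, and $\bT_i$ is ordinary there.

\subsection{Organization}
In \S\ref{sec:review} we collect the material on zero-cycles, Heegner points and Selmer groups. Steps (1), (2) and (3) are carried out in \S\ref{sec:theta}, \S\ref{sec:norms} and \S\ref{sec:applications}.

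\section{Review of zero-cycles, Heegner points and Selmer groups}\label{sec:review}

\subsection{Zero-cycles}
\subsubsection{Property $(\mathrm D_p)$}
\begin{lem}\label{lem:formal}
\begin{enumerate}
\item $X$ has $(\mathrm D_p)$ if and only if every homomorphism $\CH_0(X)\to\Z_p$ vanishes on $T(X)$.
\item If $X$ has $(\mathrm D_p)$ over a finite extension of the ground field, then $X$ has $(\mathrm D_p)$.
\item Suppose that there are correspondences $X\to Y\to X$ whose composite acts on $\CH_0(X)_\Q$ by a non-zero scalar. If $Y$ has $(\mathrm D_p)$, then so does $X$.
\end{enumerate}
\end{lem}
\begin{proof}
A torsion-free group which is not $p$-divisible has a non-zero torsion-free $p$-adic completion, hence a non-zero homomorphism to $\Z_p$. Since $\CH_0(X)/T(X)$ is finitely generated, a non-zero multiple of any homomorphism $T(X)\to\Z_p$ extends to $\CH_0(X)$. This gives (1). Parts (2) and (3) follow, because base change and correspondences preserve Albanese kernels.
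\end{proof}

\subsubsection{The pairing}\label{subsubsec:pairing}
We use covariant Chow motives, with Lefschetz motive $\mathbb L$. For an abelian variety $A$ one has $h(A)=\bigoplus_s h_s(A)$ with $h_s(A)=\mathrm{Sym}^sh_1(A)$, and $T(A)_\Q=\bigoplus_{s\geq2}\CH_0(h_s(A))$ \cite{dm,kunnemann}. For a point $P$, let $[P]_1$ be the component of $[P]$ in $\CH_0(h_1(A))$. It is additive in $P$.

Fix a homomorphism $\varphi:\CH_0(B_1\times B_2)\to\Z_p$. For $P\in B_1(L)$ and $Q\in B_2(L)$, put
$$\langle P,Q\rangle=[L:F]^{-1}\,\varphi\bigl(\Tr_{L/F}([P]_1\times[Q]_1)\bigr)\in\Q_p .$$
This is independent of $L$, bilinear, and invariant under $G_F$. We extend it $\Q_p$-bilinearly and restrict it to the summands $\sB_i$. For morphisms $f_i:S\to B_i$, the map $s\mapsto\langle f_1(s),f_2(s)\rangle$ factors through $\CH_0(S_{\overline F})$. The projectors onto $h_1(B_i)$ have fixed denominators. After multiplying $\varphi$ by a power of $p$, we therefore have
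\begin{equation}\label{eqn:integral}
[L:F]\,\langle P,Q\rangle\in\Z_p\qquad\text{for all $L$ and all }P\in\sB_1(L),\ Q\in\sB_2(L).
\end{equation}

\subsection{Heegner points}
\subsubsection{The Shimura curve}
Let $\mathbb B$ be the quaternion algebra over $\A=\A_F$ which is ramified at all real places, is ramified at $v_0$ if $[F:\Q]$ is even, and is split elsewhere. It is incoherent. Let $\sD/F$ be obtained from $\mathbb B$ by splitting one real place. The curves $X_U$ with $X_U(\C)=\sD^\times\backslash(\C\smallsetminus\R)\times\widehat\sD^\times/U$ are projective and connected over $F$. Let $\xi$ be the Hodge class, of degree one on each geometric component.

Let $\Pi_i$ be the space of $f\in\varinjlim_U\mathrm{Mor}(X_U,B_i)\otimes\Q$ which send $\xi$ to $0$ on each geometric component. It is an $E$-form of the finite part of the Jacquet--Langlands transfer of $\pi_i$ to $\mathbb B^\times$ \cite[Ch.~3]{yzz2}.

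\subsubsection{The CM field and the test vectors}
Choose a CM quadratic extension $K/F$ with the following properties.
\begin{itemize}
\item The places above $p$, and the places $\neq v_0$ of bad reduction of $B_1\times B_2$, split in $K$.
\item The place $v_0$ is ramified in $K$ if $[F:\Q]$ is even, and is split otherwise.
\item Some further finite place ramifies in $K$.
\end{itemize}
By the last condition, $K$ is linearly disjoint from $F(\bT_1,\bT_2)$, and in particular $\mu_p\not\subset K$. We may thus assume that $\sigma_i$ in (H3) is non-trivial on $K$. Replacing $\sigma_i$ by its prime-to-$p$ part, we may also assume that its profinite order is prime to $p$.

Embed $K$ in $\sD$, and let $x=[z,1]\in\varprojlim X_U$, where $z$ is the fixed point of $K^\times$ in the upper half plane. The group $\Gal(K^{\mathrm{ab}}/K)$ acts on the points $xg$, for $g\in\widehat\sD^\times$, through $\widehat K^\times$.

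Fix $\p\mid p$ with uniformizer $\varpi$. Identify $K_\p\subset\sD_\p$ with the diagonal matrices in $M_2(F_\p)$, so that $K_\p^\times/F_\p^\times=F_\p^\times$. Put $\mathcal T=\widehat K^\times/\widehat F^\times$. Let $\mathcal T^\p$ be its prime-to-$\p$ part, and let $C$ be the maximal compact subgroup of $\mathcal T^\p$.

Each $\Pi_i$ has non-zero $C$-fixed vectors, as can be checked place by place.
\begin{itemize}
\item At a split place, take the characteristic function of the units in the Kirillov model.
\item At a non-split place $v\neq v_0$, the representation is a principal series, so it has a $K_v^\times$-fixed vector.
\item Suppose that $\mathbb B$ is ramified at $v_0$. The local representation is a two-dimensional irreducible representation of the dihedral group $\mathbb B_{v_0}^\times/F_{v_0}^\times(1+\mathrm{rad})$, where $\mathrm{rad}$ is the radical of the maximal order. The image of $K_{v_0}^\times$ is generated by a reflection, which fixes a line.
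\end{itemize}
So we can choose $0\neq f_i\in\Pi_i$ which is fixed by $C$ and by the Iwahori subgroup at $\p$, and which satisfies $U_\p f_i=\alpha_if_i$ for the unit root $\alpha_i\in E$. After scaling, $f_i$ is a morphism with these invariance properties. Outside a finite set $\Sigma$ of places, containing the bad places and those above $p$, both $f_i$ are fixed by a maximal compact subgroup containing $\cO_{K,v}^\times$.

\subsubsection{The Euler system}
We drop the index $i$ when it is fixed. Let $\n$ be a square-free product of primes $\ell\notin\Sigma$ of $F$ which are inert in $K$. Write $\lambda=\ell\cO_K$, and write $k_\ell\subset k_\lambda$ for the residue fields. Put $C(\n)=\ker(C\to\prod_{\ell\mid\n}k_\lambda^\times/k_\ell^\times)$.

For $m\geq1$, let $H(m,\n)/K$ be the class field of $K^\times(1+\p^m)C(\n)\subset\mathcal T$. It is generalized dihedral over $F$, and inert primes not dividing $\n$ split completely in $H(m,\n)/K$. Put
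$$g_m=\begin{pmatrix}\varpi^m&1\\0&1\end{pmatrix}_{\!\p},\qquad g_\n=\prod_{\ell\mid\n}\begin{pmatrix}\varpi_\ell&0\\0&1\end{pmatrix}_{\!\ell},\qquad y(m,\n)=\alpha^{-m}f(xg_mg_\n)\in\sB(H(m,\n)).$$
Since $\mu_p\not\subset K$, the group $K^\times/F^\times$ meets $(1+\p^m)C$ trivially. The usual relations \cite[\S4]{nekovar} are
\begin{equation}\label{eqn:euler}
\Tr\, y(m+1,\n)=y(m,\n),\qquad \Tr\, y(m,\n\ell)=a_\ell(\pi)\,y(m,\n),
\end{equation}
together with $y(m,\n\ell)\equiv\mathrm{Frob}_\ell\,y(m,\n)$ modulo each prime above $\ell$.

Let $\Delta$ be the finite torsion subgroup of $\mathcal G=\mathcal T/K^\times C$. The quotient $\Gamma=\mathcal G/\Delta\simeq\Z_p^{[F_\p:\Q_p]}$ is the Galois group of an extension $K_\infty/K$. Let $K_m$ be the fixed field of $\Gamma^{p^m}$, and let $z_m\in\sB(K_m)$ be the trace of $y(m',1)$ for any large $m'$. The proof of the next result follows Cornut \cite{cornut}.

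\begin{prop}\label{prop:cornut}
Let $1\neq\gamma\in\Gamma$ and $r\geq0$. Then $(\gamma-1)^rz_m\neq0$ for all large $m$.
\end{prop}
\begin{proof}
The groups $\sB(K_m)$ are finitely generated, and they are torsion-free because $\bT/p$ remains irreducible over $p$-extensions of $K$. If the claim fails, then $\gamma$ fixes every $z_m$. By norm compatibility, each $z_m$ is then infinitely $p$-divisible, hence zero.

Let $t_1,\dots,t_h\in\widehat K^\times$ represent $\Delta$. It follows that $\sum_jf(xt_jg_m)$ is torsion for all large $m$. Reduction at two inert primes of different residue characteristics shows that $B$ has finite torsion over $\bigcup_mH(m,1)$. So these sums take finitely many values.

Consider the points $\mathbf x_m=(xt_jg_m)_j\in X_U^h$. Each coordinate takes a given value only finitely often, since its degree tends to infinity. Suppose that the coordinates $j\neq j'$ lie on a fixed Hecke correspondence for infinitely many $m$. For these $m$, there are $s_m\in K^\times t_j^{-1}t_{j'}$ such that $g_m^{-1}s_mg_m$ stays bounded modulo the centre. Then the $\p$-component of $s_m$ tends to $1$ in $K_\p^\times/F_\p^\times$, and its component in $\mathcal T^\p$ lies in finitely many cosets of $C$. Hence $t_j^{-1}t_{j'}\in\Delta$ is the image of some $s\in\mathcal T^\p$.

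A power of $s$ lies in $K^\times C$. Looking at the $\p$-component, we see that it lies in $C$. As $\mathcal T^\p/C$ is torsion-free, we get $s\in C$, which contradicts $j\neq j'$.

The Andr\'e--Oort conjecture is known for special points in one Hecke orbit \cite{ky,uy}. A proper special subvariety of a geometric component of $X_U^h$ has a constant coordinate or satisfies a Hecke relation between two coordinates. So the $\mathbf x_m$ are Zariski dense in some geometric component. The morphism $\sum_jf\circ\mathrm{pr}_j$ is constant there, which forces $f=0$.
\end{proof}

\subsection{Kolyvagin primes}
\subsubsection{Two kinds of primes}
Write the $p$-part of the finite group $\mathcal T/K^\times\cO_{F,\p}^\times C$ as a direct sum of cyclic groups, generated by ideles $s_j$ of finite support and of orders $o_j$. Choose $e_j\in K^\times$ with $s_j^{o_j}\in e_j\cO_{F,\p}^\times C$, and enlarge $\Sigma$ so that the $s_j$ are trivial and the $e_j$ are units outside it. For $n\geq1$, let $\Omega_n$ be generated over $K(\bT_1/p^n,\bT_2/p^n)$ by the $p^n$-th roots of the $e_j$ and their conjugates over $F$.

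We call $\ell\notin\Sigma$ an \emph{$i$-prime of level $n$} if its Frobenius in $\Omega_n/F$ is conjugate to $\sigma_i$. Such a prime is inert in $K$. Let $j$ be the other index. By (H3):
\begin{itemize}
\item $p^n$ divides $\Nm\ell+1$ and $a_\ell(\pi_i)$, and $\mathrm{Frob}_\lambda$ is trivial on $\bT_i/p^n$.
\item $a_\ell(\pi_j)$ is a $p$-adic unit, and $\rH^1(K_\lambda,\bT_j/p^n)=0$.
\end{itemize}
Since $\sigma_i^2$ fixes $\mu_{p^n}$ and has order prime to $p$, all the $e_j$ are $p^n$-th powers modulo $\lambda$. Consequently a character of $k_\lambda^\times/k_\ell^\times$ of order $p^n$ extends to a character of $\mathcal T/K^\times\cO_{F,\p}^\times C(\ell)$ of the same order. We obtain a cyclic ring class extension $K(\ell)/K$ of degree $p^n$, totally ramified at $\lambda$ and unramified elsewhere.

For a product $\n$ of such primes, of either kind, let $K(\n)$ be the compositum of the $K(\ell)$. Let $z_{m,\n}\in\sB(K_mK(\n))$ be the trace of $y(m',\n)$ for large $m'$.

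\subsubsection{Derived classes}
Let $\n$ be a product of $i$-primes of level $n$, and let $a\leq n$. Choose generators $\tau_\ell$ of $\Gal(K(\ell)/K)$, and put $D_\n=\prod_{\ell\mid\n}\sum_{b=0}^{p^n-1}b\tau_\ell^b$. By \eqref{eqn:euler}, the Kummer class of $D_\n z_{m,\n}\in\sB_i(K_mK(\n))$ modulo $p^a$ descends uniquely to
$$\kappa_\n\in\rH^1(K_m,\bT_i/p^a).$$

\begin{prop}[Kolyvagin]\label{prop:ks}
Let $\ell\nmid\n$ be an $i$-prime of level $n$, and let $\rho\in\Z[\Gal(K_m/K)]$. If $\rho\kappa_\n$ has non-zero localization at some place above $\ell$, then $\rho\kappa_{\n\ell}\neq0$.
\end{prop}
\begin{proof}
Apply the finite-singular relation to the Euler system $\rho z_{m,\n}$; see \cite[\S4]{mccallum}, and \cite[\S5]{nekovar} for Shimura curves. Up to a unit, the singular part of $\rho\kappa_{\n\ell}$ is the image of the localization of $\rho\kappa_\n$ under the isomorphism
$$p^{-a}\bigl((\Nm\ell+1)\mathrm{Frob}_\ell-a_\ell(\pi_i)\bigr):\sB_i(k_\lambda)/p^a\longrightarrow\bT_i/p^a.\qedhere$$
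\end{proof}

\subsubsection{Selmer groups}
For $a\leq n$, define $\Sel_\n(\bT_i/p^a)\subseteq\rH^1(K,\bT_i/p^a)$ by two kinds of local conditions. Away from $\n$ we impose the Kummer condition. At $\lambda\mid\n$ we impose the \emph{transverse} condition, namely triviality over $K(\ell)_\lambda$. These conditions are self-dual, and $\Sel_\n(\bT_i/p^n)[p]=\Sel_\n(\bT_i/p)$. A superscript $\pm$ denotes an eigenspace of $\Gal(K/F)$.

\begin{lem}[cf.~{\cite[\S1.5]{howard}}]\label{lem:updown}
Let $\ell\nmid\n$ be an $i$-prime of level $n$. If $\Sel_\n(\bT_i/p)^\pm$ has non-zero localization at $\lambda$, then $\dim\Sel_{\n\ell}(\bT_i/p)^\pm=\dim\Sel_\n(\bT_i/p)^\pm-1$. Otherwise the dimension goes up by one.
\end{lem}
\begin{proof}
The local Tate pairing makes $\rH^1(K_\lambda,\bT_i/p)^\pm$ a hyperbolic quadratic plane. Its only isotropic lines are the unramified line and the transverse line. By global duality, the image of the Selmer group with no condition at $\lambda$ is an isotropic line.
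\end{proof}

\section{The pairing vanishes on CM points}\label{sec:theta}
\begin{thm}\label{thm:theta}
For all $f_1'\in\Pi_1$ and $f_2'\in\Pi_2$, we have $\langle f_1'(x),f_2'(x)\rangle=0$.
\end{thm}
Applying this to translates of $f_1$ and $f_2$, we see that all the points $f_1(xg)$ are orthogonal to all the points $f_2(xg')$. In this section we fix an embedding $\Q_p\subset\C$.

\subsection{The generating series}
Let $V=(\sD,\mathrm{nrd})$, a quadratic space of dimension four and trivial discriminant. The group $\mathrm{GSpin}(V)$ consists of the pairs in $\sD^\times\times\sD^\times$ of equal norm, and its Shimura surfaces map to the products $X_U\times X_U$. By \S\ref{subsubsec:pairing}, the function $(s_1,s_2)\mapsto\langle f_1'(s_1),f_2'(s_2)\rangle$ defines a linear form $\iota$ on their Chow groups of zero-cycles. We normalize $\iota$ by the volume of the level, so that it is compatible with pull-back.

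For $\Phi\in\mathcal S(\widehat V^2)$ and a totally positive semi-definite $\beta\in\mathrm{Sym}_2(F)$, let $Z(\beta,\Phi)$ be Kudla's special zero-cycle \cite{kudla}. For $g\in\Sp_4(\A)$, put
$$W_\beta(g)=\iota\bigl(Z(\beta,\omega(g_f)\Phi)\bigr)\,W_{\beta,\infty}(g_\infty),\qquad \Theta_\Phi(g)=\sum_\beta W_\beta(g).$$
Here $\omega$ is the Weil representation, and $W_{\beta,\infty}$ is the holomorphic Whittaker function of weight two. We use the following results.

\begin{thm}[{Yuan--Zhang--Zhang \cite[Thms.~1.2 and 1.3]{yzz1}}]\label{thm:yzz}
Consider the Shimura varieties of a quadratic space over $F$ of signature $(b,2)$ at one real place and positive definite at the others.
\begin{enumerate}
\item The generating series of special divisors in the Chow group converges and is automorphic of weight $1+b/2$.
\item The image of the generating series of codimension $r$ under a linear form on the Chow group is automorphic of genus $r$ and weight $1+b/2$, provided that it converges absolutely.
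\end{enumerate}
\end{thm}

\begin{lem}\label{lem:singular}
If $\det\beta=0$, then $W_\beta=0$.
\end{lem}
\begin{proof}
The cycle $Z(0,\Phi)$ is a combination of classes $\xi\times\xi$, and $f_i'(\xi)=0$. If $\beta$ has rank one, then $Z(\beta,\Phi)$ is a combination of Hodge classes on components of translates of the diagonal. So it suffices to show that the form
$$(f_1',f_2')\longmapsto\sum_{s\in\xi}\langle f_1'(s),f_2'(s)\rangle$$
vanishes, where the sum is taken with multiplicities on one geometric component of $X_U$. This form does not depend on $U$, and by Galois invariance it does not depend on the component. It is therefore $\widehat\sD^\times$-invariant. It vanishes because $\pi_1$ and $\pi_2$ are self-dual and not isomorphic.
\end{proof}

\subsection{Convergence}
\begin{prop}\label{prop:convergence}
The series $\Theta_\Phi$ converges absolutely.
\end{prop}
\begin{proof}
We adapt the method of \cite{pollack}. Implied constants depend only on $F$, $\iota$ and $\Phi$.

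\emph{Coefficients.} Let $\mathbf K\subset\Sp_4(\A)$ be the standard maximal compact subgroup. Write $\mathrm m(\alpha)=\mathrm{diag}(\alpha,{}^t\alpha^{-1})$ and $\beta[\alpha]={}^t\alpha\beta\alpha$. For totally positive definite $\beta$ and $\alpha\in\mathrm{GL}_2(\A)$, we have
\begin{equation}\label{eqn:coefficient}
\sup_{k\in\mathbf K}|W_\beta(\mathrm m(\alpha)k)|=b(\Lambda)\prod_{v\mid\infty}\det(\beta[\alpha_v])\,e^{-2\pi\,\mathrm{tr}\,\beta[\alpha_v]} .
\end{equation}
Here $b(\Lambda)\geq0$ depends only on the isometry class of the quadratic lattice $\Lambda=(F^2\cap\alpha_f\widehat\cO_F^2,\beta)$, because $W_\beta(\mathrm m(\gamma)g)=W_{\beta[\gamma]}(g)$ for $\gamma\in\mathrm{GL}_2(F)$.

Moreover, $b(\Lambda)=0$ unless the values of $\beta$ on $\Lambda$ lie in a certain fixed fractional ideal. We consider only such lattices. Let $\mathrm d(\Lambda)=\Nm(\det\beta)|\det\alpha_f|^{-2}$. There are finitely many classes with $\mathrm d(\Lambda)\leq Y$; let $\mathcal A(Y)$ be the maximum of $b$ on them. It suffices to prove that $\mathcal A(Y)\ll Y$.

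\emph{A Fourier--Jacobi coefficient.} Let $\mathrm d(\Lambda_0)\leq Y$. By Minkowski's theorem, we may choose coordinates in which $\Lambda_0$ is given by a form with upper left entry $t$ and by an upper triangular $\alpha_f$ with upper left entry $a_f$, where
$$1\ll\mu:=\Nm(t)|a_f|^{-2}\ll Y^{1/2}.$$
Put $a_v=t_v^{-1/2}$ at the real places, and put $\phi_t=\sum_{\beta_{11}=t}W_\beta$.

Choose $e\in V$ of norm $t$. As in the proof of Theorem \ref{thm:yzz}(2), the splitting $V=Fe\oplus e^\perp$ expresses $\phi_t$ as a finite sum of products of two factors. One is a unary Jacobi theta series. The other is a generating series of special divisors on a Shimura curve attached to $e^\perp$. By Theorem \ref{thm:yzz}(1) and Lemma \ref{lem:singular}, $\phi_t$ is a cusp form on the Jacobi group $J=\mathrm{SL}_2\ltimes\mathrm{Heis}$. In particular,
$$S=\sup\bigl\{|\phi_t(g)|:g\in J(\A)\,\mathrm m(\mathrm{diag}(a,1))\,\mathbf K\bigr\}$$
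is finite.

Each $W_\beta$ with $\beta_{11}=t$ is a Fourier coefficient of $\phi_t$, so $|W_\beta|\leq S$ on the same set. Take $\alpha=\left(\begin{smallmatrix}a&u\\0&d\end{smallmatrix}\right)$ with $\beta[\alpha_\infty]=1$ in \eqref{eqn:coefficient}. This gives
\begin{equation}\label{eqn:bS}
b(\Lambda)\ll S
\end{equation}
for every lattice $\Lambda$ with the same $t$ and $a_f$, including $\Lambda_0$.

\emph{Bounding $S$.} By reduction theory for $\mathrm{SL}_2$, we have $S\leq\sup\sum_{\beta_{11}=t}|W_\beta(\mathrm m(\alpha)k)|$, where $\alpha$ is as above and $|d|\gg1$. Write
$$\beta[\alpha_\infty]=\begin{pmatrix}1&\varrho\\\varrho&\varrho^2+\nu\end{pmatrix},\qquad \varrho,\nu\in F\otimes\R,\quad \nu\text{ totally positive}.$$
The vector $\varrho$ runs over a translate of a rescaled fractional ideal of covolume $\asymp|ad|\gg\mu^{-1/2}$. For fixed $\varrho$, the vector $\nu$ lies in a translate of one of covolume $\asymp|d|^2\gg1$. Hence each unit cube contains $O(\mu^{1/2})$ pairs $(\varrho,\nu)$. Also $\mathrm d(\Lambda)=\mu\,\Nm(\nu)|d|^{-2}\ll\mu\,\Nm(\nu)$.

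Split the sum according to whether $\Tr\,\nu\leq R$, and use \eqref{eqn:bS} on the tail. This gives
$$S\ll\mu^{1/2}\Bigl(\mathcal A\bigl(c_1\mu R^{[F:\Q]}\bigr)+e^{-R}S\Bigr)$$
for a constant $c_1$. Take $R=\log Y$. For large $Y$, the second term is absorbed in the left side, and we obtain $\mathcal A(Y)\leq Y^{1/3}\mathcal A(Y^{2/3})$. Iteration gives $\mathcal A(Y)\ll Y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:theta}}
We need two facts about an irreducible cuspidal representation $\Xi$ of $\Sp_4(\A)$.
\begin{itemize}
\item[(a)] If the partial standard $L$-function of $\Xi$ has a pole at $s=1$, then $\Xi$ has a non-zero theta lift to $\mathrm O(V')$ for some quadratic space $V'/F$ of dimension four and trivial discriminant \cite[Thm.~7.2.5]{kr}. In particular, for a suitable such $V'$, each $\Xi_v$ is a quotient of the Weil representation of $V_v'$.
\item[(b)] Suppose that $\Xi_v$ is a quotient of the Weil representations of two even-dimensional spaces with the same discriminant which lie in different Witt towers. Then the sum of their dimensions is at least $12$ \cite{sz}.
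\end{itemize}

By Theorem \ref{thm:yzz}(2), Lemma \ref{lem:singular} and Proposition \ref{prop:convergence}, the map $\Phi\mapsto\Theta_\Phi$ is an $\Sp_4(\widehat F)$-equivariant map to holomorphic cusp forms of weight two. Suppose that it has a non-zero projection to some $\Xi$.

Then every $\Xi_v$ is a quotient of the Weil representation of $(\mathbb B_v,\mathrm{nrd})$. This is clear at the finite places. At a real place, $\Xi_v$ is the irreducible module of lowest weight two, which is generated by the Gaussian of the positive definite space $\mathbb B_v$.

The form $\iota$ is an eigenvector for almost all Hecke operators of $\mathrm{SO}(V)$, with the eigenvalues of $\pi_1\otimes\pi_2$. The unramified theta correspondence \cite{rallis} gives, away from a finite set of places,
$$L(s,\Xi,\mathrm{std})=\zeta_F(s)\,L(s,\pi_1\times\pi_2).$$
This has a pole at $s=1$, since the second factor does not vanish there \cite{shahidi}. Let $V'$ be as in (a). By (b), $V_v'\simeq(\mathbb B_v,\mathrm{nrd})$ at every place. This contradicts the product formula for Hasse invariants, because $\mathbb B$ is incoherent.

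Therefore $\iota(Z(\beta,\Phi))=0$ for all $\beta$ and $\Phi$. Let $\beta$ be the Gram matrix of an $F$-basis of $K\subset V$, and let $\Phi$ be the characteristic function of a small neighbourhood of this basis. At a level fixing $f_1'$ and $f_2'$, the image of $Z(\beta,\Phi)$ is a non-zero positive combination of Galois conjugates of $(x,x)$. Since the pairing is Galois invariant, $\langle f_1'(x),f_2'(x)\rangle=0$. \qed

\section{Points of arbitrary rank as norms}\label{sec:norms}
\begin{thm}\label{thm:key}
Under the hypotheses of \S\ref{subsec:hyp}, we have $\langle P_1,P_2\rangle=0$ for all $P_1\in\sB_1(F)$ and $P_2\in\sB_2(F)$.
\end{thm}
We may assume that $P_i\notin p\sB_i(F)$. Since $p$ is odd, $P_i\notin p\sB_i(K)$. Put
$$R_i=\begin{cases}\Z_pP_i&\text{if }\dim\Sel_1(\bT_i/p)\text{ is odd},\\0&\text{otherwise.}\end{cases}$$
We shall see that the second case does not occur. Let $\delta$ denote the Kummer map modulo $p^n$.

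\subsection{Choosing the primes}
\begin{prop}\label{prop:primes}
There are integers $m,a,r_1,r_2$ with the following property. For every $n\geq\max(m,a)$ and $i=1,2$, there is a product $\n_i$ of $r_i$ distinct $i$-primes of level $n$ such that
\begin{enumerate}
\item $\Sel_{\n_i}(\bT_i/p^n)=\delta(R_i)$, and
\item $\kappa_{\n_i}\neq0$ in $\rH^1(K_m,\bT_i/p^a)$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $i$ and omit it. For a product $\n$ of primes at which $\delta(R)$ is locally trivial, put
$$s^+(\n)=\dim\Sel_\n(\bT/p)^+-\mathrm{rk}\,R,\qquad s^-(\n)=\dim\Sel_\n(\bT/p)^-.$$
Both are non-negative, and $s^+(1)\equiv s^-(1)\pmod 2$. Let $r=\max(s^+(1),s^-(1))$. Fix $1\neq\gamma\in\Gamma$. By Proposition \ref{prop:cornut}, there are $m$ and $a$ with $(\gamma-1)^r\kappa_1\neq0$. We may take them to be the same for both indices $i$.

We add $r$ primes one at a time, keeping the condition $(\gamma-1)^{r-j}\kappa_\n\neq0$ after $j$ steps. Suppose that $j<r$ primes have been chosen. Since $\rH^0(K_m,\bT/p)=0$, we may regard all classes as elements of $\rH^1(K_m,\bT/p^n)$. The element $\sigma=\sigma_i$ acts on this group as an involution, because $\sigma^2\in G_{K_m}$. The class $\kappa'=(\gamma-1)^{r-j-1}\kappa_\n$ is not fixed by $\gamma$, so it does not lie in $\delta(R)$.

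Let $\mathcal H$ be a finite $\sigma$-stable subgroup containing $\delta(R)$, $\Sel_\n(\bT/p)$ and $\kappa'$. There is a $\sigma$-equivariant homomorphism $h:\mathcal H\to\bT/p^n$ such that
\begin{itemize}
\item $h(\delta(R))=0$ and $h(\kappa')\neq0$;
\item $h$ is non-zero on $\Sel_\n(\bT/p)^\pm$ whenever $s^\pm(\n)>0$.
\end{itemize}
Indeed, both eigenspaces of $\sigma$ on $\bT/p^n$ are isomorphic to $\Z/p^n$. On each eigenspace of $\mathcal H/\delta(R)$, we need a character which is non-zero on at most two given non-zero elements. It exists because a group is not the union of two proper subgroups.

Put $\Omega=\Omega_nK_m$. The group $\Gal(\Omega/K_m)$ has a normal Sylow $p$-subgroup whose composition factors under conjugation are one-dimensional. Since $\bT/p$ is irreducible of dimension two, $\rH^1(\Gal(\Omega/K_m),\bT/p^n)=0$. By absolute irreducibility, evaluation of cocycles therefore gives a surjection $G_\Omega\to\Hom(\mathcal H,\bT/p^n)$; compare \cite[\S3]{mccallum}. Choose $g\in G_\Omega$ mapping to $h$.

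The element $\sigma^2$ acts trivially on $\bT/p^n$ and has order prime to $p$, so every cocycle vanishes on it. Hence, for $c\in\mathcal H$,
$$c\bigl((g\sigma)^2\bigr)=c(g)+c(\sigma g\sigma^{-1})=2h(c).$$
By the Chebotarev density theorem, there is a new $i$-prime $\ell$ of level $n$ such that localization at a place above $\ell$ is given on $\mathcal H$ by $2h$.

Then $\delta(R)$ is locally trivial at $\ell$, and $(\gamma-1)^{r-j-1}\kappa_{\n\ell}\neq0$ by Proposition \ref{prop:ks}. By Lemma \ref{lem:updown}, each $s^\pm$ drops by one if it is positive, and becomes $1$ if it is zero. After $r$ steps both are zero, and $\kappa_\n\neq0$. The group $\Sel_\n(\bT/p^n)$ then contains $\delta(R)\simeq R/p^n$ and has $p$-rank $\mathrm{rk}\,R$, which gives (1).
\end{proof}

\subsection{Choosing a cyclic extension}
Put $\n=\n_1\n_2$ and $\widetilde L=K_nK(\n)$. A fixed basis of $\Gamma$ and the generators $\tau_\ell$ identify $\widetilde G=\Gal(\widetilde L/K)$ with $(\Z/p^n)^t$, where $t$ is independent of $n$. Let $\widetilde y_i=z_{n,\n}\in\sB_i(\widetilde L)$.

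\begin{prop}\label{prop:line}
There is a constant $e$ such that, for infinitely many $n$, there is a cyclic subextension $L/K$ of $\widetilde L$ of degree $p^n$ with the following properties.
\begin{enumerate}
\item $L/K$ is totally ramified at every prime dividing $\n$.
\item Let $y_i=\Tr_{\widetilde L/L}\,\widetilde y_i$. For each $i$, there are at least $n-e$ integers $j\in[1,n]$ such that $y_i$ has non-zero components at the characters of $\Gal(L/K)$ of order $p^j$.
\end{enumerate}
\end{prop}
\begin{proof}
The primes of the other kind have unit Hecke eigenvalues for $\pi_i$. So, by \eqref{eqn:euler}, the trace of $\widetilde y_i$ to $K_mK(\n_i)$ is a unit multiple of $z_{m,\n_i}$. By Proposition \ref{prop:primes}(2), there is a linear form $u_i:\sB_i(\widetilde L)\to\Z_p$ with $u_i(D_{\n_i}z_{m,\n_i})\not\equiv0\pmod{p^a}$. Put
$$\theta_{i,n}=\sum_{g\in\widetilde G}u_i(g\widetilde y_i)\,g\in\Z_p[\widetilde G].$$
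Let $b=\max(a,m)$. Modulo $p^a$, the coefficients of the operator ``trace followed by $D_{\n_i}$'' form a function on $\widetilde G/p^b\widetilde G$. Hence $\theta_{i,n}$ has non-zero image in the fixed finite ring $(\Z/p^a)[(\Z/p^b)^t]$.

Lift the $\theta_{i,n}$ to the compact ring $\Z_p[[X_1,\dots,X_t]]$. Along a subsequence of $n$, they converge to non-zero series $\theta_1$ and $\theta_2$. Choose $\mathbf c\in(\Z_p^\times)^t$ at which the homogeneous parts of lowest degree of both series are non-zero. The substitution $1+X_j\mapsto(1+X)^{c_j}$ sends both $\theta_i$ to series outside $(p,X)^e$, for some $e$. The same then holds for the $\theta_{i,n}$, for large $n$ in the subsequence.

Let $L$ be cut out by $\mathbf c:\widetilde G\to\Z/p^n$. It satisfies (1), because the $c_j$ are units. Suppose that $y_i$ has zero components at the characters of order $p^j$. Then the image of $\theta_{i,n}$ is divisible by the $p^j$-th cyclotomic polynomial in $1+X$, which lies in $(p,X)$. This can happen for fewer than $e$ values of $j$.
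\end{proof}

\subsection{The congruence}
\begin{prop}\label{prop:glue}
There is a constant $e'$ such that, for all large $n$ as in Proposition \ref{prop:line} and for $i=1,2$, there is $b_i\in\sB_i(L)\cap\Q_p[\Gal(L/K)]\,y_i$ with
$$\Tr_{L/K}\,b_i=0,\qquad p^{e'}P_i-b_i\in p^n\sB_i(L).$$
\end{prop}
\begin{proof}
Omit $i$, and let $\tau$ generate $G=\Gal(L/K)$. Put $\mathbf W=\bT\otimes\Q_p/\Z_p$ and
$$\mathfrak a=\sB(L)\cap(\tau-1)\Q_p[G]\,y,\qquad \mathcal S=(\mathfrak a\otimes\Q_p/\Z_p)^G.$$
The space $\mathfrak a\otimes\Q_p$ is a sum of at least $n-e$ fields $\Q_p(\mu_{p^j})$. On each of them, $\tau-1$ has determinant of valuation one. Therefore
\begin{equation}\label{eqn:size}
\#\mathcal S\geq p^{n-e}.
\end{equation}
The trace vanishes on $\mathfrak a$, so $p^n\mathcal S=0$. As $\mathfrak a$ is saturated in $\sB(L)$, the Kummer map embeds $\mathcal S$ in $\rH^1(L,\bT/p^n)^G=\rH^1(K,\bT/p^n)$. A class $c\in\mathcal S$ restricts over $L$ to $\delta(b)$, where $b\in\mathfrak a$ and $(\tau-1)b=p^nb'$ with $b'\in\mathfrak a$.

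We claim that $p^{e_1}c\in\Sel_{\n_i}(\bT/p^n)$ for a constant $e_1$ independent of $n$. We check this at each finite place $w$ of $K$.

\emph{Places $w\nmid p\n$.} The extension $L/K$ is unramified at $w$. So the image of $c$ in $\rH^1(K_w,\mathbf W)$ lies in the unramified subgroup. That subgroup is finite, and it is zero at good places.

\emph{Places $w\mid p$.} Let $\mathbf W^-$ be the unramified quotient of $\mathbf W$. The local Kummer image is contained in the kernel of $\rH^1(\cdot,\mathbf W)\to\rH^1(\cdot,\mathbf W^-)$ with finite index \cite[\S2]{greenberg}. Thus the image of $c$ in $\rH^1(K_w,\mathbf W^-)$ lies in $\rH^1(G_w,\mathbf W^-(L_w))$, where $G_w$ is the decomposition group. The module $\mathbf W^-(L_w)$ is finite, because the unit root is not a root of unity. Since $G_w$ is cyclic, this cohomology group has order at most $\#\mathbf W^-(K_w)$.

\emph{Places $w$ dividing $\n/\n_i$.} Here $\rH^1(K_w,\bT/p^n)=0$.

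\emph{Places $w=\lambda\mid\n_i$.} We have $L_\lambda=K(\ell)_\lambda$, since $\lambda$ splits completely in $K_nK(\n/\ell)$. Put $D=\sum_{j=0}^{p^n-1}j\tau^j$. Then $b=Db'$, because $(\tau-1)D=p^n$ on $\mathfrak a$ and $\tau-1$ is injective there. The group $G$ acts trivially on the reduction at $\lambda$. So the reduction of $b$ is $\frac12p^n(p^n-1)$ times that of $b'$. Hence $\delta(b)$ is locally trivial, and $c$ is transverse.

This proves the claim, so $p^{e_1}\mathcal S\subseteq\delta(R)$ by Proposition \ref{prop:primes}(1). The classes in $\mathcal S$ are unramified outside $\Sigma$ and $\n$, and $\n$ has $r_1+r_2$ prime factors. Hence the $p$-rank of $\mathcal S$ is bounded independently of $n$.

By \eqref{eqn:size}, $\#(p^{e_1}\mathcal S)\geq p^{n-e'}$ for a constant $e'$. For large $n$, this forces $R=\Z_pP$ and $\delta(p^{e'}P)\in\mathcal S$, which is the assertion.
\end{proof}

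\subsection{Proof of Theorem \ref{thm:key}}
Put $P_i'=p^{-n}(p^{e'}P_i-b_i)\in\sB_i(L)$. This is a point whose trace to $K$ is $p^{e'}P_i$.

We have $\langle b_1,b_2\rangle=0$ by Theorem \ref{thm:theta}. We have $\langle P_1,b_2\rangle=\langle b_1,P_2\rangle=0$, because the pairing is Galois invariant and the $b_i$ have trace zero. Since $[L:F]=2p^n$, the bound \eqref{eqn:integral} gives
$$2p^{2e'-n}\langle P_1,P_2\rangle=[L:F]\,\langle P_1',P_2'\rangle\in\Z_p .$$
This holds for infinitely many $n$, so $\langle P_1,P_2\rangle=0$. \qed

\section{Applications to Albanese kernels}\label{sec:applications}

\subsection{Moving zero-cycles to CM fields}
\begin{lem}\label{lem:move}
Let $Y$ be a non-zero abelian variety over a CM field $M$. Let $q$ be a prime and let $N_0>[M:\Q]$. Then $\CH_0(Y)_\Q$ is spanned by $[0]$ and by the traces of points in $Y(MF')$, where $F'$ runs over the totally real fields of prime degree $>N_0$ which embed in $\Q_q$.
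\end{lem}
\begin{proof}
Put $\mathcal Y=\mathrm{Res}_{M/\Q}Y$. Base change to $M$, followed by the projection $\mathcal Y_M\to Y$, gives a map $\CH_0(\mathcal Y)_\Q\to\CH_0(Y)_\Q$. It is surjective. Indeed, a point of $Y(L)$ lifts to the point of $\mathcal Y(L)=Y(L\otimes_\Q M)$ whose other components vanish. The trace of this lift maps to the trace of the given point plus a multiple of $[0]$. So it suffices to move a closed point $s$ of $\mathcal Y$ to points defined over the fields $F'$.

Choose a smooth geometrically integral curve $\mathcal C\subset\mathcal Y$ through $s$ and $0$. Let $g$ be its genus and $\mathcal J$ its Jacobian. Let $\mathcal C^0$ be the component of $\mathcal C(\R)$ through $0$. We claim that, for all large $N$, the linear system
$$\mathcal L_N=\bigl|\,2s+(N-2\deg s)[0]\,\bigr|$$
contains a real divisor consisting of $N$ distinct real points.

The class of $2(s-\deg s\cdot[0])$ lies in the compact connected group $\mathcal J(\R)^0$. The sum map $(\mathcal C^0)^g\to\mathcal J(\R)^0$ is a local diffeomorphism on a non-empty open set $\mathcal U$. For some $j\geq3$, the sum of $j$ copies of the image of $\mathcal U$ is the whole group. For $N\geq jg$, we thus find a divisor in $\mathcal L_N$ made of $j$ blocks from $\mathcal U$ and $N-jg$ further points of $\mathcal C^0$. If two of its points coincide, move one of them slightly and correct the class using a block that contains neither. Repeating this proves the claim.

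Now take $N>N_0$ prime and so large that $\mathcal L_N$ is very ample. Being reduced and totally real is a non-empty open condition on $\mathcal L_N(\R)$. Being reduced and containing a $\Q_q$-point is a non-empty open condition on $\mathcal L_N(\Q_q)$, as one sees from a general member through $0$. The universal divisor over $\mathcal L_N$ is irreducible. Hilbert's irreducibility theorem with weak approximation gives an irreducible member over $\Q$ which satisfies both conditions.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cm}}\label{subsec:proof-cm}
We use motives over $M$ with coefficients in $\Q_p$. Let $N$ be a summand of $h(Y)$. We call a linear form on $\CH_0(N)$ \emph{bounded} if it is bounded on the image of $\CH_0(Y)$. This notion does not depend on the presentation of $N$, since a morphism of motives is a finite $\Q_p$-combination of integral correspondences.

The algebra $\mathsf E\otimes\Q_p$ splits $h_1(A)$ into motives of rank one. By Lemma \ref{lem:formal}(1) and \S\ref{subsubsec:pairing}, it suffices to show that every bounded form $\varphi_0$ on
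$$\CH_0(N_1\otimes N_2\otimes h(A_3))$$
vanishes. Here $N_1$ and $N_2$ are two of these rank one motives, possibly equal, and $A_3$ is a power of $A$. Let $\eta_1,\eta_2:G_M\to\Z_p^\times$ be the characters of $N_1$ and $N_2$. On an inertia group above $p$, each $\eta_i$ equals $1$ or $\varepsilon$.

\subsubsection{The algebraic case}
Suppose that $\eta_1\eta_2=\varepsilon$ on every inertia group above $p$. Then $\eta_1\eta_2\varepsilon^{-1}$ has finite order. By Faltings' isogeny theorem, $N_2\simeq N_1^\vee\otimes\mathbb L$ over a finite extension of $M$.

The complement of the unit motive in $N_1\otimes N_1^\vee$ is finite dimensional and has zero realization, so it is zero \cite{kimura}. Thus $N_1\otimes N_2\otimes h(A_3)\simeq\mathbb L\otimes h(A_3)$ over that extension. This motive has $\CH_0=0$, and rational Chow groups inject under field extension. So there is nothing to prove.

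\subsubsection{Twisting}
Otherwise, by conjugate self-duality, there is a place $w\mid p$ such that $\eta_1=\eta_2=1$ on the inertia group $I_w$ and $\eta_1=\eta_2=\varepsilon$ on $I_{w^c}$.

Let $F$ be the maximal totally real subfield of $M$. Choose a place $v_0\nmid2p$ of $F$ above which $A$ has good reduction, and whose Frobenius in $M(\mu_{p-1})$ is complex conjugation. Then $v_0$ is inert in $M$, and $p-1$ divides $\Nm v_0+1$. So $M_{v_0}^\times/F_{v_0}^\times$ has a tame character of order $p-1$.

By the Grunwald--Wang theorem, this character is the local component of a character $\nu:G_M\to\mu_{p-1}\subset\Z_p^\times$ which is unramified above $p$. Put $\chi=\nu/\nu^c$. Then $\chi\chi^c=1$ and $\chi(I_{v_0})=\mu_{(p-1)/2}$. Define
$$\psi_1=\eta_1\chi,\qquad\psi_2=\eta_2\chi^{-1}.$$

Let $E\subset\Q_p$ be generated by $\mu_{p-1}$ and by all images of $\mathsf E$. It is a CM field in which $p$ splits completely. Take the isogeny factor of $A$ to which $N_i$ belongs, extend its multiplications to $\cO_E$ by the tensor construction, and twist it by $\chi^{\pm1}$. This gives an abelian variety $A_i$ as in \S\ref{subsec:hyp}, with character $\psi_i$. Let $N_i'\subset h_1(A_i)$ be the corresponding rank one motive. Then
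$$N_1'\otimes N_2'\simeq N_1\otimes N_2 .$$

Conditions (H1) and (H2) hold by construction. For (H3), let $\zeta$ generate $\mu_{(p-1)/2}$. Since $p\geq7$, we have $\zeta^2\neq\pm1$. Since $p$ is unramified in $M$, we can choose $\rho\in I_w$, $\rho'\in I_{w^c}$ and $\rho''\in I_{v_0}$ with
$$\varepsilon(\rho)=-\zeta^{-1},\qquad\varepsilon(\rho')=\zeta,\qquad\chi(\rho'')=\zeta^{-1}.$$
The triple $(\varepsilon,\psi_1,\psi_2)$ takes the value $(-1,1,\zeta^2)$ at $\sigma_1=\rho\rho'\rho''$. It takes the value $(-1,\zeta^2,1)$ at $\sigma_2=\rho\rho'(\rho'')^{-1}$. This is (H3).

\subsubsection{Conclusion}
Put $Y=A_1\times A_2\times A_3$. Regard $\varphi_0$ as a bounded form on $\CH_0(Y)$ which factors through $N_1'\otimes N_2'\otimes h(A_3)$. It vanishes on $[0]$.

Apply Lemma \ref{lem:move}, with $q$ the residue characteristic of $v_0$ and with $N_0>p$. It remains to show that $\varphi_0$ vanishes on the trace of each point $(P_1,P_2,P_3)\in Y(M')$, where $M'=MF'$.

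The hypotheses of \S\ref{subsec:hyp} hold for $M'/FF'$. Condition (H1) is clear. Condition (H2) holds because $FF'$ has a place with completion $F_{v_0}$. For (H3), the image of $G_{M'}$ under $(\varepsilon,\psi_1,\psi_2)$ has index dividing the prime $[F':\Q]>p$ in the image of $G_M$. Both images are closed subgroups of $(\Z_p^\times)^3$, so they are equal.

Put $B_i=\mathrm{Res}_{M'/FF'}(A_i)_{M'}$, and let $\varphi$ be the composite
$$\CH_0(B_1\times B_2)\longrightarrow\CH_0\bigl((A_1\times A_2)_{M'}\bigr)\xrightarrow{\ \times[P_3]\ }\CH_0(Y_{M'})\xrightarrow{\ \Tr\ }\CH_0(Y)\xrightarrow{\ \varphi_0\ }\Q_p .$$
The first map is base change followed by projection. The form $\varphi$ is bounded, so after scaling it has values in $\Z_p$.

Regard $P_i$ as a point of $B_i(FF')$, and project it to $\sB_i(FF')$. Up to the scaling, the value of $\varphi_0$ on the trace of $(P_1,P_2,P_3)$ is $\langle P_1,P_2\rangle$. It vanishes by Theorem \ref{thm:key}. \qed

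\subsection{Proof of Theorem \ref{thm:fermat}}\label{subsec:proof-fermat}
We use the inductive structure of Shioda--Katsura \cite{sk}. Let $\phi_1$ and $\phi_2$ be diagonal forms of degree $d$, each in at least two variables. The rule $((\mathbf x:u),(\mathbf y:v))\mapsto(v\mathbf x:u\mathbf y)$ defines a dominant, generically finite rational map
$$\{\phi_1(\mathbf x)+u^d=0\}\times\{\phi_2(\mathbf y)-v^d=0\}\dashrightarrow\{\phi_1(\mathbf x)+\phi_2(\mathbf y)=0\}.$$
By induction, $X$ is dominated by a product $\mathcal C_1\times\cdots\times\mathcal C_n$ of diagonal plane curves of degree $d$ over $k$. Their coefficients are among $\pm1$ and the $a_i$, so they have good reduction above $p$.

Put $M=k(\mu_d)$, a CM field in which $p$ is unramified. Over $M$, the group $\mu_d^3/\mu_d$ acts on $\mathcal C_j$. It splits each Tate module of the Jacobian $\mathcal J_j$, after extension of scalars, into lines indexed by distinct non-real characters $\vartheta$ of the group. So $\mathcal J_j$ has CM over $M$ by a product of CM subfields of $\Q(\mu_d)$, in which $p$ splits completely.

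Complex conjugation carries the $\vartheta$-line to the $\vartheta^{-1}$-line, and these two lines are dual under the Weil pairing. Hence the CM is conjugate self-dual. By Theorem \ref{thm:cm}, $\prod_j\mathcal J_j$ has $(\mathrm D_p)$ over $M$.

The motive $h(\mathcal C_j)=\mathbf 1\oplus h_1(\mathcal J_j)\oplus\mathbb L$ is a summand of $h(\mathcal J_j)$. By Lemma \ref{lem:formal}(3), $\prod_j\mathcal C_j$ has $(\mathrm D_p)$ over $M$. The graph of the dominant map to $X$, composed with its transpose, acts on $\CH_0(X_M)_\Q$ by the degree of the map. A second application of Lemma \ref{lem:formal}(3), followed by Lemma \ref{lem:formal}(2), shows that $X$ has $(\mathrm D_p)$.

Finally, $\mathrm{Alb}(X)=0$ because $n\geq2$. So the last assertion of the theorem follows from Lemma \ref{lem:formal}(1). \qed

\begin{thebibliography}{YZZ13}
\bibitem[Be87]{beilinson} A. Beilinson, \emph{Height pairing between algebraic cycles}, Lecture Notes in Math. 1289, Springer, 1987.
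\bibitem[Bl84]{bloch} S. Bloch, \emph{Algebraic cycles and values of $L$-functions}, J. Reine Angew. Math. 350 (1984).
\bibitem[BR15]{br} J. H. Bruinier and M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi 3 (2015).
\bibitem[\c CW08]{cw} M. \c Ciperiani and A. Wiles, \emph{Solvable points on genus one curves}, Duke Math. J. 142 (2008).
\bibitem[Co02]{cornut} C. Cornut, \emph{Non-trivialit\'e des points de Heegner}, C. R. Math. Acad. Sci. Paris 334 (2002).
\bibitem[CV07]{cv} C. Cornut and V. Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, London Math. Soc. Lecture Note Ser. 320, 2007.
\bibitem[DM91]{dm} C. Deninger and J. Murre, \emph{Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. 422 (1991).
\bibitem[GL]{gl} E. Gazaki and J. Love, \emph{Hyperelliptic curves mapping to abelian varieties and applications to Beilinson's conjecture for zero-cycles}, preprint, 2023.
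\bibitem[Gr99]{greenberg} R. Greenberg, \emph{Iwasawa theory for elliptic curves}, Lecture Notes in Math. 1716, Springer, 1999.
\bibitem[HS]{hs} T. Hiranouchi and R. Sugiyama, \emph{Divisibility and torsion in higher Chow groups over arithmetic fields}, arXiv:2609.11178.
\bibitem[Ho04]{howard} B. Howard, \emph{The Heegner point Kolyvagin system}, Compos. Math. 140 (2004).
\bibitem[Ki05]{kimura} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. 331 (2005).
\bibitem[KY14]{ky} B. Klingler and A. Yafaev, \emph{The Andr\'e--Oort conjecture}, Ann. of Math. 180 (2014).
\bibitem[Ko91]{kolyvagin} V. Kolyvagin, \emph{On the structure of Selmer groups}, Math. Ann. 291 (1991).
\bibitem[Ku97]{kudla} S. Kudla, \emph{Algebraic cycles on Shimura varieties of orthogonal type}, Duke Math. J. 86 (1997).
\bibitem[KR94]{kr} S. Kudla and S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).
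\bibitem[K\"u94]{kunnemann} K. K\"unnemann, \emph{On the Chow motive of an abelian scheme}, Proc. Sympos. Pure Math. 55, Part 1, 1994.
\bibitem[LS96]{ls} A. Langer and S. Saito, \emph{Torsion zero-cycles on the self-product of a modular elliptic curve}, Duke Math. J. 85 (1996).
\bibitem[Mc91]{mccallum} W. McCallum, \emph{Kolyvagin's work on Shafarevich--Tate groups}, London Math. Soc. Lecture Note Ser. 153, 1991.
\bibitem[Mu69]{mumford} D. Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969).
\bibitem[Ne07]{nekovar} J. Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, London Math. Soc. Lecture Note Ser. 320, 2007.
\bibitem[Ot00]{otsubo} N. Otsubo, \emph{Selmer groups and zero-cycles on the Fermat quartic surface}, J. Reine Angew. Math. 525 (2000).
\bibitem[Po]{pollack} A. Pollack, \emph{Automatic convergence for Siegel modular forms}, preprint, 2024.
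\bibitem[QZ]{qz} C. Qiu and W. Zhang, \emph{Vanishing results in Chow groups for the modified diagonal cycles}, preprint, 2022.
\bibitem[Ra82]{rallis} S. Rallis, \emph{Langlands' functoriality and the Weil representation}, Amer. J. Math. 104 (1982).
\bibitem[Ras90]{raskind} W. Raskind, \emph{On $K_1$ of curves over global fields}, Math. Ann. 288 (1990).
\bibitem[Sc00]{scheiderer} C. Scheiderer, \emph{Sums of squares of regular functions on real algebraic varieties}, Trans. Amer. Math. Soc. 352 (2000).
\bibitem[Sh81]{shahidi} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).
\bibitem[SK79]{sk} T. Shioda and T. Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. 31 (1979).
\bibitem[SZ15]{sz} B. Sun and C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).
\bibitem[UY14]{uy} E. Ullmo and A. Yafaev, \emph{Galois orbits and equidistribution of special subvarieties: towards the Andr\'e--Oort conjecture}, Ann. of Math. 180 (2014).
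\bibitem[YZZ09]{yzz1} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Kohnen--Zagier theorem over totally real fields}, Compos. Math. 145 (2009).
\bibitem[YZZ13]{yzz2} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184, Princeton University Press, 2013.
\end{thebibliography}
\end{document}
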